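\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dv}{div}

\title{Singular cones in the quasilinear one-phase free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quasilinear one-phase problem of Alt, Caffarelli, and Friedman can have singular minimizers in dimension $4$ and singular stable cones in dimension $3$. The integrands are smooth, uniformly elliptic, and depend only on $|\nabla u|$. They make one term in the stability inequality for axially symmetric solutions very large.
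\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a bounded domain $B\subset\R^n$ and $\lambda>0$, the quasilinear one-phase functional is
\begin{equation}\label{Eq:J}
J[u]:=\int_B\big(F(|\nabla u|^2)+\lambda\chi_{\{u>0\}}\big)\,dx,
\end{equation}
where $F\in C^\infty([0,\infty))$ satisfies, for some positive constants $c$ and $C$,
\begin{equation}\label{Eq:F}
F(0)=0,\qquad c\le F'(q)\le C,\qquad 0\le F''(q)\le \frac{C}{1+q}.
\end{equation}
A function $u\ge0$ is a \emph{global minimizer} if it minimizes $J$ in every ball among functions with the same trace. We ask in which dimensions the free boundary $\partial\{u>0\}$ of a minimizer can be singular.

The functional \eqref{Eq:J} was introduced by Alt, Caffarelli, and Friedman \cite{ACF84}, and problems of this kind describe jets and cavities in compressible fluids \cite{ACF85}. It is proved in \cite{ACF84} that the free boundary is smooth outside a set of zero $\mathcal H^{n-1}$ measure, and everywhere if $n=2$.

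Much more is known for the Alt--Caffarelli functional \cite{AC}, that is, for $F(q)=q$. In that case stable cones are flat for $n=3$ by Caffarelli, Jerison, and Kenig \cite{CJK}, and for $n=4$ by Jerison and Savin \cite{JS}. A recent preprint \cite{OAI} proves that minimizing cones are flat up to $n=6$, while De Silva and Jerison \cite{DJ} found a singular one for $n=7$. For the $p$-Laplacian see \cite{DP}, and \cite{Pet} for full regularity in low dimensions when $p$ is close to $2$. Estimates on the singular set in quasilinear problems are the subject of the recent paper \cite{DNY}.

It is natural to expect the low-dimensional theorems to hold in the whole class \eqref{Eq:F}, since these functionals have the same symmetries as the Alt--Caffarelli one. We have found no singular minimizer in the literature below dimension $7$ for an integrand depending only on $|\nabla u|$. Here we show that the theorems of \cite{CJK} and \cite{JS} both fail in this class.

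Stable solutions satisfy the stability inequality
\begin{equation}\label{Eq:Stab}
\int_{\partial\{u>0\}}F'H\varphi^2\le\int_{\{u>0\}}\big(F'|\nabla\varphi|^2+2F''(\nabla u\cdot\nabla\varphi)^2\big),
\end{equation}
where $H$ is the mean curvature of the free boundary. We write $x=(x',z)\in\R^{n-1}\times\R$ and $\rho=|x'|$, and call $u$ \emph{axially symmetric} if it depends only on $\rho$ and $z$. Karakhanyan and Sanz-Perela \cite{KS} classified such solutions of the Alt--Phillips problem in low dimensions (see \cite{FR} for the Alt--Caffarelli case). They test a stability inequality with the product of a derivative of the solution and a Hardy weight. Applied to \eqref{Eq:Stab}, their choice $\varphi=u_\rho\eta$ gives
\begin{equation}\label{Eq:StabAx}
(n-2)\int_{\{u>0\}}F'\,\frac{u_\rho^2}{\rho^2}\,\eta^2\le\int_{\{u>0\}}u_\rho^2\big(F'|\nabla\eta|^2+2F''(\nabla u\cdot\nabla\eta)^2\big).
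\end{equation}
This forces flatness in low dimensions when $F''$ is small (Proposition~\ref{Prop:Axial}). The last term has no counterpart on the left, and in our examples $F''$ is very large along long gradient lines of $u$. Our main result is that flatness can then fail, even for minimizers.

\begin{theorem}\label{Th:Min}
There exist $F$ satisfying \eqref{Eq:F}, $\lambda>0$, and a $1$-homogeneous global minimizer $u$ of $J$ in $\R^4$ whose zero set is a double cone $\{|z|\ge\tau_1\rho\}$, with $\tau_1>0$.
\end{theorem}

Since $F$ is increasing, Fubini's theorem shows that $u$ remains a global minimizer when extended trivially to $\R^n$. Thus, for every $n\ge4$, the singular set of a minimizer can have dimension $n-4$. For stable solutions we can go down one more dimension. This is optimal, because the free boundary of a planar cone is a line.

\begin{theorem}\label{Th:Stable}
There exist $F$ satisfying \eqref{Eq:F}, $\lambda>0$, and a stable cone $u$ in $\R^3$ whose zero set is a double cone. Moreover, for some $\delta_0>0$, the function $u$ has strictly less energy than every other compactly supported perturbation $v\ge0$ with $|v-u|\le\delta_0|x|$.
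\end{theorem}

We do not know whether singular \emph{minimizers} exist in $\R^3$ for some $F$ satisfying \eqref{Eq:F}. Our integrands are not powers, so the theorems say nothing about the $p$-Laplacian.

In both theorems $F$ is a smoothing of $F_0(q)=(q-1)_+$. The cone is harmonic near its free boundary and is close to the function $\rho$ in a neighborhood of $\{z=0\}$, where $F''$ is huge. There, a perturbation of small energy must be almost constant along long horizontal rays, and a Hardy inequality in $z$ then makes it almost zero. The two halves of the cone therefore decouple, and each half is stable because $u_z$ does not change sign in it. In this step we again combine a derivative of $u$ with a Hardy weight, now to prove stability rather than to contradict it. Large perturbations are excluded by a compactness argument and a calibration for $F_0$, which is explicit when $n=4$.

Some of the ingredients have well-known precedents. Adapting the integrand to a prescribed cone goes back to Morgan \cite{Mor} for anisotropic area; see also \cite{MY}. Minimality is deduced from foliations by sub- and supersolutions in \cite{BDG,DPP,DJ}, and in \cite{SY} for thin, almost cylindrical Alt--Phillips cones.

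\subsection*{Organization of the paper}
Section~\ref{Sec:Prelim} contains the definitions and the second variation. In Section~\ref{Sec:Axial} we prove \eqref{Eq:StabAx} and its consequence for small $F''$. The cones and the integrands are built in Section~\ref{Sec:Construction}. In Section~\ref{Sec:Small} we prove a quantitative stability estimate and Theorem~\ref{Th:Stable}. Section~\ref{Sec:Limit} studies the limit integrand $F_0$ in $\R^4$, and Section~\ref{Sec:Min} completes the proof of Theorem~\ref{Th:Min}. An elementary computation is left to the appendix.

\section{Definitions and preliminary results}\label{Sec:Prelim}

\subsection{Cones and their second variation}
We set $r=|x|$ and $\tau=|z|/\rho$. By a \emph{cone} we mean a $1$-homogeneous function $u\ge0$ such that, away from the origin, $\Omega:=\{u>0\}$ is a smooth domain, $u$ is smooth in $\overline\Omega$, and
\begin{equation}\label{Eq:EL}
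\dv\big(F'(|\nabla u|^2)\nabla u\big)=0\ \text{ in }\Omega,\qquad |\nabla u|=Q\ \text{ on }\partial\Omega.
\end{equation}
Here $Q>0$ is determined by $2Q^2F'(Q^2)-F(Q^2)=\lambda$. On $\partial\Omega$ we let $\nu=\nabla u/Q$, and $H$ is the tangential divergence of $\nu$. Unless stated otherwise, $F$ and its derivatives are evaluated at $|\nabla u|^2$.

Let $A:=F'\,\mathrm{Id}+2F''\nabla u\otimes\nabla u$. On $\partial\Omega$ the equation reads $(F'+2Q^2F'')u_{\nu\nu}=-F'HQ$. Since $|\nabla u|$ is constant there, every partial derivative $u_i$ satisfies
\begin{equation}\label{Eq:Jacobi}
\dv(A\nabla u_i)=0\ \text{ in }\Omega,\qquad A\nabla u_i\cdot\nu+F'Hu_i=0\ \text{ on }\partial\Omega.
\end{equation}
We say that $u$ is \emph{stable} if \eqref{Eq:Stab} holds, that is, if
\[
\cQ(\varphi):=\int_\Omega A\nabla\varphi\cdot\nabla\varphi-\int_{\partial\Omega}F'H\varphi^2\ge0\qquad\text{for all }\varphi\in C_c^\infty(\R^n\setminus\{0\}).
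\]

\begin{lemma}\label{Lem:SecondVar}
Let $\hat u$ be a smooth extension of $u|_\Omega$ to $\R^n\setminus\{0\}$ which is negative outside $\overline\Omega$. Then, in a ball containing the support of $\varphi$,
\[
J[(\hat u+t\varphi)_+]=J[u]+t^2\cQ(\varphi)+O(t^3).
\]
\end{lemma}

\begin{proof}
Let $\hat v=\hat u+t\varphi$ and $\Omega_t=\{\hat v>0\}$. Evaluating $F$, $F'$, and $A$ at $\hat u$, we have
\[
F(|\nabla\hat v|^2)+\lambda=2F'\nabla\hat u\cdot\nabla\hat v+G+t^2A\nabla\varphi\cdot\nabla\varphi+O(t^3),\qquad G:=\lambda+F-2F'|\nabla\hat u|^2 .
\]
The function $\dv(F'\nabla\hat u)$ vanishes in $\Omega$. Both it and $\hat v$ are $O(t)$ in $\Omega_t\setminus\Omega$, a set of measure $O(t)$. Integrating by parts, the integral of the first term over $\Omega_t$ is therefore independent of $t$ up to $O(t^3)$.

On $\partial\Omega$ we have $G=0$ and $\partial_\nu G=2Q^2F'H$, and the boundary moves by $-t\varphi/Q+O(t^2)$ in the direction $\nu$. Hence $\int_{\Omega_t}G-\int_\Omega G=-t^2\int_{\partial\Omega}F'H\varphi^2+O(t^3)$.
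\end{proof}

\subsection{H\"older estimates}
We will use the following classical fact \cite{GG}, \cite[Chapter 7]{Giu}. Suppose that $v$ minimizes, in a ball of radius at least $1$ and with Lipschitz boundary data, a functional whose integrand lies between $|\nabla v|^2-C$ and $|\nabla v|^2+C$. Then $v$ satisfies local $C^{0,\gamma}$ and $H^1$ estimates up to the boundary. They depend only on $n$, $C$, the Lipschitz constant of the data, and the local supremum of $|v|$.

\section{The stability condition for axially symmetric cones}\label{Sec:Axial}

The following is the argument of \cite{KS}, adapted to $J$. It shows that the integrands in our theorems must be far from the Dirichlet one.

\begin{proposition}\label{Prop:Axial}
Let $n\ge3$ and let $u$ be a stable axially symmetric cone. Then \eqref{Eq:StabAx} holds for every axially symmetric $\eta\in C^\infty_c(\{\rho>0\})$. If in addition
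\[
\varkappa:=\sup_{q>0}\Big(1+\frac{2qF''(q)}{F'(q)}\Big)<\frac4{n-2},
\]
then $u$ depends only on $z$.
\end{proposition}

\begin{proof}
For $i<n$ we have $u_i=u_\rho\,x_i/\rho$, and $A$ acts as $F'$ on the angular directions. Thus \eqref{Eq:Jacobi} gives $\dv(A\nabla u_\rho)=(n-2)F'u_\rho/\rho^2$, with the same boundary condition for $u_\rho$. Integrating by parts,
\[
\cQ(u_\rho\eta)=\int_\Omega u_\rho^2\Big(A\nabla\eta\cdot\nabla\eta-(n-2)F'\frac{\eta^2}{\rho^2}\Big),
\]
which is \eqref{Eq:StabAx}.

Since $|u_\rho|\le C\rho/r$, we may take by approximation $\eta=\rho^{-(n-2)/2}\zeta(r)$, where $\zeta$ is a cut-off equal to $1$ on $[1,R]$ and supported in $[1/2,2R]$. Using $A\le\varkappa F'\,\mathrm{Id}$ and homogeneity,
\[
0\le\cQ(u_\rho\eta)\le C+(n-2)\Big(\varkappa\,\frac{n-2}4-1\Big)\log R\int_{\Omega\cap\partial B_1}F'\,\frac{u_\rho^2}{\rho^{n}} .
\]
Letting $R\to\infty$ we obtain $u_\rho\equiv0$.
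\end{proof}

\section{Construction of the cones and of the integrands}\label{Sec:Construction}

From now on $n\in\{3,4\}$. We fix a small angle $\alpha$ as in Lemma~\ref{Lem:Leaves} and set $\tau_0=\cot\alpha$. Constants may depend on $\alpha$, but not on the small parameter $\eps$ introduced next.

For $\eps>0$, let $\beta_\eps$ be a smooth even function with $\eps\le\beta_\eps\le1$ and
\[
\beta_\eps=1\ \text{ on }[0,\eps/2]\cup[\tau_0+\eps,\infty),\qquad \beta_\eps=\eps\ \text{ on }[\eps,\tau_0].
\]
Let also $\beta_0=\chi_{\{|\tau|>\tau_0\}}$. For $\eps\ge0$ we define $U=U_\eps$ by
\begin{equation}\label{Eq:ODE}
(1+\tau^2)U''=-(n-2)\beta_\eps\,p,\qquad p:=U-\tau U',\qquad U(0)=1,\quad U'(0)=0 .
\end{equation}
Since $p'=-\tau U''$, we have $p\ge1$ and $U$ is concave. It has a first positive zero $\tau_1=\tau_1(\eps)$, which is simple, and $\tau_1>\tau_0+\eps$ for small $\eps$. We set
\[
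u_\eps:=\rho\,U_\eps(\tau)\ \text{ in }\Omega=\{\tau<\tau_1\},\qquad u_\eps:=0\ \text{ elsewhere},
\]
and we write $Z=\{\tau>\tau_1\}$.

In $\Omega$ we have $|\nabla u_\eps|^2=q(\tau):=p^2+(U')^2$, and $q'=-2U''(\tau p-U')$. For a function $w=w(\tau)$, a direct computation gives
\[
\rho\,\dv(w\nabla u_\eps)=w\big((n-2)p+(1+\tau^2)U''\big)-w'(\tau p-U').
\]
Therefore $\dv(w_\eps\nabla u_\eps)=0$ if $w_\eps$ is defined by
\begin{equation}\label{Eq:w}
(\log w_\eps)'=\frac{(n-2)(1-\beta_\eps)\,p}{\tau p-U'},\qquad w_\eps=1\ \text{ on }[\tau_0+\eps,\infty).
\end{equation}

For $\eps>0$ the function $q$ increases strictly from $1$ to $\infty$. Hence we can define $F_\eps$ by
\[
F_\eps(0)=0,\qquad F_\eps'(q(\tau))=w_\eps(\tau),\qquad F_\eps'=w_\eps(0)\ \text{ on }[0,1].
\]
The function $w_\eps$ is positive, nondecreasing, and constant both near $0$ and for large $\tau$. So $F_\eps$ is smooth and satisfies \eqref{Eq:F}. For $\eps=0$ we set $F_0(q)=(q-1)_+$. Finally, for $\eps\ge0$ let
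\[
Q_\eps^2=q(\tau_1),\qquad \lambda_\eps=2Q_\eps^2-F_\eps(Q_\eps^2).
\]
Then, for $\eps>0$, the function $u_\eps$ is a cone for $F_\eps$ and $\lambda_\eps$.

When $\eps=0$ we have $u_0=\rho$ in $\{\tau\le\tau_0\}$, the function $u_0$ is harmonic in $\{\tau_0<\tau<\tau_1\}$, and $w_0=\min\{1,\tau/\tau_0\}^{n-2}$. As $\eps\to0$, equations \eqref{Eq:ODE} and \eqref{Eq:w} give:
\begin{itemize}
\item $U_\eps\to U_0$ in $C^1_{\rm loc}([0,\infty))$ and in $C^\infty_{\rm loc}((\tau_0,\infty))$;
\item $|\nabla u_\eps-e_\rho|\le C\eps$ in $\{\tau\le\tau_0+\eps\}$;
\item $w_\eps\to w_0$ and $F_\eps\to F_0$ uniformly on $[0,\infty)$, and $\lambda_\eps\to\lambda_0=Q_0^2+1$.
\end{itemize}
Moreover, $(\log w_\eps)'\le(n-2)/\tau$, so that
\begin{equation}\label{Eq:wLower}
w_\eps\ge c\min\{1,\tau\}^{n-2}.
\end{equation}

We now drop the index $\eps$. For a competitor $v\ge0$ we write $\delta=v-u$ and
\[
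\cL(v):=F(|\nabla v|^2)+\lambda\chi_{\{v>0\}},\qquad
\cD:=F(|\nabla v|^2)-F(|\nabla u|^2)-2w\nabla u\cdot\nabla\delta\quad\text{in }\Omega.
\]
Since $F$ is convex and $F'=1$ near $Q^2$, we have
\begin{equation}\label{Eq:Convex}
\cD\ge w|\nabla\delta|^2,\qquad \cL(v)\ge(|\nabla v|^2+Q^2)\chi_{\{v>0\}}.
\end{equation}
The next lemma expresses that $F''$ is large.

\begin{lemma}\label{Lem:Stiff}
Let $I\subset(0,\tau_0)$ be a compact interval. There are $\mu_I,C_I>0$ such that, for small $\eps>0$ and at every point with $\tau\in I$,
\[
\cD\ge2\mu\,\delta_\rho-C_I\,\eps\mu^2\qquad\text{whenever }|\mu|\le\mu_I .
\]
\end{lemma}

\begin{proof}
On a slightly larger interval we have $w'\ge c$ and $q'\le C\eps$. Thus, if $q_0=|\nabla u|^2$ and $|\mu|$ is small, there is $q_\mu$ with $F'(q_\mu)=w+\mu$ and $|q_\mu-q_0|\le C\eps|\mu|$. By convexity, for all $q\ge0$,
\[
F(q)\ge F(q_\mu)+(w+\mu)(q-q_\mu)\ge F(q_0)+(w+\mu)(q-q_0)-C\eps\mu^2 .
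\]
Taking $q=|\nabla v|^2$ gives $\cD\ge(w+\mu)|\nabla\delta|^2+2\mu\nabla u\cdot\nabla\delta-C\eps\mu^2$. We conclude using $w+\mu\ge c$ and $|\nabla u-e_\rho|\le C\eps$.
\end{proof}

\section{Strict stability}\label{Sec:Small}

We first write $J[v]-J[u]$ as the integral of a convenient density. Let $\vartheta\in[0,\pi/2]$ be the angle between $x$ and the axis, let $e_\vartheta=r\nabla\vartheta$, and let $\{\vartheta=\vartheta_1\}$ be the free boundary. Fix $g\in C^\infty([0,1])$ vanishing near $0$, with $0\le g<1$ on $[0,1)$, $g(1)=1$, and $g'(1)=0$. In $Z$ set $X=Q\,g(\vartheta/\vartheta_1)e_\vartheta$, so that $X=\nabla u$ and $\dv X=QH$ on $\partial\Omega$. Define
\[
\sigma:=\begin{cases}2w\nabla u&\text{in }\Omega,\\ 2X&\text{in }Z,\end{cases}
\qquad e:=\cL(v)-\cL(u)-\dv(\delta\sigma).
\]
The field $\sigma$ is bounded, and it is locally Lipschitz away from the origin. Hence $J[v]-J[u]=\int e$ when $\delta$ has compact support. Note that $e=\cD-\lambda\chi_{\{v=0\}}$ in $\Omega$. We measure the size of a perturbation by
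\[
\cN:=\cD\chi_{\{v>0\}}+\min\{1,\tau\}^{n-7/2}\,\frac{\delta^2}{r^2}\quad\text{in }\Omega,\qquad\cN:=\frac vr\quad\text{in }Z .
\]

\begin{proposition}\label{Prop:Small}
There are $\tau'\in(0,\tau_0)$ and $\delta_0,c,C>0$ such that the following holds for all small $\eps>0$. Let $v\in H^1_{\rm loc}(\R^n)$ be nonnegative, with $\delta=v-u_\eps$ compactly supported. If $L\ge0$ and $|\delta|\le\delta_0r$ in $\{z>L\}$, then
\[
\int_{\{z>L\}}e\ge c\int_{\{z>L\}}\cN-C\int_{\{z=L,\ \tau>\tau'\}}\frac{\delta^2}r .
\]
The same holds in $\{z<-L\}$, and the last term is absent if $L=0$.
\end{proposition}

\begin{proof}
All sets below are intersected with $\{z>L\}$.

\underline{Step 1:} \emph{A strict supersolution.} In the closed sector $S=\{\tau_0\le\tau\le\tau_1(0)\}$ consider $f=-\partial_zu_0=-U_0'(\tau)$, continued harmonically to a neighborhood of $S$. It is harmonic and $0$-homogeneous. It is positive in $S$ except on $\{\tau=\tau_0\}$, where it vanishes, and by \eqref{Eq:Jacobi} it satisfies $\partial_\nu f+Hf=0$ on the free boundary.

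Choose a smooth positive function $h(\tau)$, constant near $\tau_0$, with $\partial_\nu h+Hh<0$ on the free boundary. With $m=(n-2)/2$ and $\gamma>0$, set $\psi=r^{-m}(f+\gamma h)$. Then
\[
r^{m+2}\Delta\psi=-m^2f+\gamma\,(r^2\Delta h-m^2h),
\]
which is negative in $S$ if $\gamma$ is small. Let $b$ be a smooth $(-1)$-homogeneous field which equals $\nabla\log\psi$ near $S$ and vanishes near the axis. We have $\dv b+|b|^2=\Delta\psi/\psi$ near $S$. By continuity there are $\tau'<\tau_0$ and $c>0$ such that, for all small $\eps$,
\begin{equation}\label{Eq:Riccati}
\dv b+\frac{|b|^2}{(1-c)w}\le-\frac c{r^2}\ \text{ in }\{\tau'\le\tau\le\tau_1\},\qquad H+b\cdot\nu\le-\frac cr\ \text{ on }\partial\Omega .
\end{equation}

\underline{Step 2:} \emph{The region $\{\tau>\tau'\}$.} We claim that there, if $\delta_0$ is small,
\begin{equation}\label{Eq:Inner}
e-\dv(\delta^2b)\ge c\,\cN .
\end{equation}

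In $\Omega\cap\{v>0\}$ we have $e=\cD\ge c\cD+(1-c)w|\nabla\delta|^2$. Completing the square and using \eqref{Eq:Riccati} gives \eqref{Eq:Inner}.

In $\Omega\cap\{v=0\}$ we have $u\le\delta_0r$, so we are close to the free boundary and $w=1$. Also $\nabla\delta=-\nabla u$ and $e=|\nabla u|^2-Q^2$ almost everywhere. Thus
\[
e-\dv(\delta^2b)=|\nabla u-ub|^2-Q^2-(\dv b+|b|^2)u^2 .
\]
The function $|\nabla u-ub|^2-Q^2$ vanishes on $\partial\Omega$, with normal derivative $-2Q^2(H+b\cdot\nu)\ge c/r$. So it is nonnegative nearby, and \eqref{Eq:Inner} follows.

In $Z\cap\{v=0\}$ both sides vanish. In $Z\cap\{v>0\}$, by \eqref{Eq:Convex},
\begin{align*}
e-\dv(v^2b)&\ge Q^2-|X+vb|^2-2v\dv X-v^2\dv b\\
&\ge Q^2(1-g^2)-2v(\dv X+X\cdot b)-Cv^2/r^2 .
\end{align*}
Near $\partial\Omega$ we have $\dv X+X\cdot b\le-c/r$ by \eqref{Eq:Riccati}, and away from $\partial\Omega$ we have $1-g^2\ge c$. Since $v\le\delta_0r$, the right-hand side is at least $cv/r$ in both cases. This proves the claim.

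Let $\Gamma=\{\tau=\tau'\}$. Integrating \eqref{Eq:Inner},
\begin{equation}\label{Eq:InnerInt}
\int_{\{\tau>\tau'\}}e\ge c\int_{\{\tau>\tau'\}}\cN-C\int_\Gamma\frac{\delta^2}r-C\int_{\{z=L,\ \tau>\tau'\}}\frac{\delta^2}r .
\end{equation}

\underline{Step 3:} \emph{A Hardy inequality in $\{\tau<\tau'\}$.} Here $v>0$, so $e=\cD$. By \eqref{Eq:wLower} and \eqref{Eq:Convex}, $\rho^{n-2}\cD\ge cz^{n-2}\delta_z^2$. Let $k=\gamma' z^{n-3}\tau^{1/2}$ with $\gamma'>0$ small. Then
\[
z^{n-2}\delta_z^2\ge-(k\delta^2)_z+(k_z-k^2z^{2-n})\delta^2\ge-(k\delta^2)_z+cz^{n-4}\tau^{1/2}\delta^2 .
\]
We integrate over the vertical segments $L<z<\tau'\rho$. The boundary term at $z=L$ is nonnegative, and we obtain
\begin{equation}\label{Eq:OuterInt}
\int_{\{\tau<\tau'\}}e\ge c\int_{\{\tau<\tau'\}}\cN-C\int_\Gamma\frac{\delta^2}r .
\end{equation}

\underline{Step 4:} \emph{The trace on $\Gamma$.} The constants in \eqref{Eq:InnerInt} and \eqref{Eq:OuterInt} do not change if $\delta_0$ and $\eps$ are decreased. It is therefore enough to prove that, for any given $M$,
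\begin{equation}\label{Eq:Trace}
M\int_\Gamma\frac{\delta^2}r\le C\int_{\{\tau<\tau'\}}\cN
\end{equation}
once $\delta_0$ and $\eps$ are small, with $C$ independent of $M$.

We argue on each horizontal ray $\{(\rho\omega,z):\rho>z/\tau'\}$ with $|\omega|=1$, and by scaling we take $z=1$. Let $\rho'=1/\tau'$ and $\delta'=\delta(\rho')$, and let $P>2\rho'$. On $[\rho',P]$ we apply Lemma~\ref{Lem:Stiff} with
\[
\mu=-M\delta'\rho^{2-n}\,\frac{P-\rho}{P-\rho'},
\]
which is admissible if $\delta_0$ is small in terms of $M$ and $P$. Integrating by parts, for small $\eps$ we get
\[
\int_{\rho'}^P\cD\rho^{n-2}d\rho\ge2M\delta'\Big(\delta'-\fint_{\rho'}^P\delta\Big)-C_P\eps M^2\delta'^2\ge\frac M2\delta'^2-\frac{2M}{\sqrt P}\int_{\rho'}^P\rho^{-1/2}\delta^2d\rho .
\]
Since $\rho^{n-2}\cN\ge\rho^{n-2}\cD+c\rho^{-1/2}\delta^2$, choosing $P\ge M^2$ gives $M\delta'^2\le C\int_{\rho'}^\infty\cN\rho^{n-2}d\rho$. Integrating over the rays we obtain \eqref{Eq:Trace}.
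\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Stable}]
Take $n=3$ and $\eps>0$ small. If $|v-u_\eps|\le\delta_0r$ everywhere, Proposition~\ref{Prop:Small} with $L=0$ gives $J[v]-J[u_\eps]\ge c\int\cN$, which is positive unless $v=u_\eps$. This applies to $v=(\hat u+t\varphi)_+$ for small $t$, so $u_\eps$ is stable by Lemma~\ref{Lem:SecondVar}.
\end{proof}

\section{The limit problem in dimension four}\label{Sec:Limit}

In this section $n=4$ and $\eps=0$. All functions are axially symmetric and even in $z$, and formulas are written for $z\ge0$. Solving \eqref{Eq:ODE} we find
\[
u_0=\Big(\rho-\frac{d_+^2}\rho\Big)_+,\qquad d:=z\sin\alpha-\rho\cos\alpha,\qquad Q^2=8(1+\cos\alpha).
\]
In particular $\partial_zu_0=-2\sin\alpha\,d_+/\rho$ in $\Omega$, and $\cL(v)=(\max\{|\nabla v|^2,1\}+Q^2)\chi_{\{v>0\}}$.

\subsection{A calibration}
We consider functions of the form $v_t=\rho-D_t^2/\rho$ in the set $\{0\le D_t\le\rho\}$. Let $\Delta_2=\partial_\rho^2+\partial_z^2$. In $\R^4$ we have $\rho\Delta v=\Delta_2(\rho v)$, and therefore
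\begin{equation}\label{Eq:LeafEq}
\rho\Delta v_t=2\big(1-|\nabla D_t|^2-D_t\Delta_2D_t\big),\qquad |\nabla v_t|=2|e_\rho-\nabla D_t|\ \text{ on }\{v_t=0\}.
\end{equation}
For $t\le0$ we take $D_t=d+t$. Then $v_t$ is a vertical translate of $u_0$, it is harmonic, and $|\nabla v_t|=Q$ on $\{v_t=0\}$. For $t>0$ we take the functions $D_t$ of Lemma~\ref{Lem:Leaves}. By that lemma and \eqref{Eq:LeafEq}, we then have $\Delta v_t>0$, and $|\nabla v_t|>Q$ on $\{v_t=0\}$.

The graphs of the $v_t$ foliate $\{(x,s):\rho>0,\ 0\le s\le\rho\}$. Those with $t>0$ lie below the graph of $u_0$, and those with $t<0$ lie above it. Let $\phi(x,s)=\nabla v_t(x)$, where $t$ is the leaf through $(x,s)$. With $D=\sqrt{\rho(\rho-s)}$,
\[
\phi=\Big(1+\frac{D^2}{\rho^2}\Big)e_\rho-\frac{2D}\rho\nabla D_t .
\]
As a function of $(x,D)$, the field $\phi$ is bounded, locally Lipschitz, and smooth on each side of $\{D=d\}$. It equals $e_\rho$ at $s=\rho$, and its vertical component $\phi^z$ vanishes on $\{z=0\}$. By Lemma~\ref{Lem:Leaves}(d),
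\begin{equation}\label{Eq:phiz}
|\phi^z(x,s)-\partial_zu_0(x)|\le C\,|D-d_+|/\rho\qquad\text{for }x\in\Omega .
\end{equation}

Define
\[
\Theta(x,s):=2\int_0^s\phi(x,s')\,ds',\qquad W(x,s):=Q^2-|\phi|^2-\dv_x\Theta .
\]
Using $D$ as the variable of integration, we see that $\Theta$ is $C^1$ up to $s=\rho$. Also $|\Theta|\le C\rho$. Since $\nabla v_t=\phi(x,v_t)$, we have $\partial_sW=-2\Delta v_t$ and $W(x,0)=Q^2-|\phi(x,0)|^2$. Consequently:
\begin{itemize}
\item if $x\in Z$, then $W(x,\cdot)\equiv0$;
\item if $x\in\Omega$, then $W(x,0)<0$, and $W(x,\cdot)$ is strictly decreasing on $[0,u_0(x)]$ and constant on $[u_0(x),\rho]$.
\end{itemize}

Given $v\ge0$, let $\bar v=\min\{v,\rho\}$. By the chain rule,
\[
(|\nabla\bar v|^2+Q^2)\chi_{\{v>0\}}=\big(|\nabla\bar v-\phi(x,\bar v)|^2+W(x,\bar v)\big)\chi_{\{v>0\}}+\dv[\Theta(x,\bar v)] .
\]
For $v=u_0$ the left-hand side is $\cL(u_0)$ and the square vanishes. Subtracting, we obtain
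\begin{equation}\label{Eq:Calibration}
e=E_1+E_2+E_3+\dv\Xi,\qquad\Xi:=\Theta(x,\bar v)-\Theta(x,u_0)-\delta\sigma,
\end{equation}
with the three nonnegative terms
\begin{align*}
E_1&=\cL(v)-(|\nabla\bar v|^2+Q^2)\chi_{\{v>0\}},\\
E_2&=|\nabla\bar v-\phi(x,\bar v)|^2\chi_{\{v>0\}},\\
E_3&=W(x,\bar v)\chi_{\{v>0\}}-W(x,u_0)\chi_\Omega .
\end{align*}

\subsection{Rigidity}
Let $K_{L,P}=\{|z|<L,\ \rho<P\}$ and $P_L=1+L/\tau'$. We fix $\tau''\in(\tau_0,\tau_1)$. Decreasing $\delta_0$ if necessary, we may assume that the bound $|v-u_0|\le\delta_0r$ at a point implies $v>0$ if $\tau\le\tau''$, and $v<\rho$ if $\tau=\tau''$.

\begin{proposition}\label{Prop:Rigid}
Let $v\in C(\R^4)\cap H^1_{\rm loc}(\R^4)$ be nonnegative, axially symmetric, and even in $z$. Assume that $\delta=v-u_0$ satisfies $|\delta|\le\delta_0r$ for $r\ge1$, that
\begin{equation}\label{Eq:Finite}
\int_{\{|z|>1\}}\cN+\int_{\{|z|<1,\ \rho>P_1\}}\cD<\infty,
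\end{equation}
and that
\begin{equation}\label{Eq:Box}
\int_{K_{L,P}}e\le C\int_{\{|z|=L,\ \tau>\tau'\}}\frac{\delta^2}r\qquad\text{for all }L\ge1,\ P\ge P_L .
\end{equation}
Then $v=u_0$.
\end{proposition}

\begin{proof}
We integrate \eqref{Eq:Calibration} over $K_{L,P}$ and show that the flux of $\Xi$ disappears in the limit.

\underline{Step 1:} \emph{Horizontal rays.} In $\{\tau<\tau_0\}$ we have $\cD=(|\nabla v|^2-1)_+-2w\delta_\rho$ with $w=\tau^2/\tau_0^2$. Hence
\begin{equation}\label{Eq:D0}
\cD\ge2w(\delta_\rho)_-+2(1-w)(\delta_\rho)_++(\delta_\rho)_+^2 .
\end{equation}
By \eqref{Eq:Finite}, $\int^\infty\rho^{-1/2}\delta^2d\rho<\infty$ for almost every $z>1$. The same then holds for every $z>0$, because $\rho^2\cD\ge cz^2\delta_z^2$. Thus $\liminf_{\rho\to\infty}|\delta(\rho,z)|=0$. Integrating \eqref{Eq:D0} from infinity, and noting that $w\rho^2$ is constant along each ray, we get for $\rho\ge\max\{2z/\tau_0,P_1\}$ and almost every $z$
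\begin{equation}\label{Eq:Ray}
\rho^2\big(\delta_-+w|\delta|\big)(\rho,z)\le C\int_\rho^\infty\cD(\tilde\rho,z)\,\tilde\rho^2\,d\tilde\rho .
\end{equation}

\underline{Step 2:} \emph{The lateral boundary.} On $\{\rho=P,\ |z|<L\}$ with $P$ large we have $|\Xi|\le C(\delta_-+w|\delta|)$. By \eqref{Eq:Ray} and \eqref{Eq:Finite}, the flux through this set tends to $0$ as $P\to\infty$.

\underline{Step 3:} \emph{The top and the bottom.} Let $N(L)=\int_{\{z=L\}}\cN$. By \eqref{Eq:Finite} there is a sequence $L\to\infty$, of heights at which Step 1 applies, with $LN(L)\to0$. We claim that along it
\begin{equation}\label{Eq:Top}
\int_{\{z=L\}}|\Xi^z|\le CLN(L).
\end{equation}
By scaling we may assume that $L=1$ and that $N=N(1)\le1$.

In $Z$ we have $|\Xi^z|\le Cv$, whose integral is at most $CN$. In $\Omega$, extend $\phi^z$ and $D$ by zero for $s>\rho$. Then $\Xi^z=2\int_{u_0}^v(\phi^z-\partial_zu_0)\,ds$. From \eqref{Eq:phiz} and $|D^2-d_+^2|\le\rho|s-u_0|$ we obtain
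\begin{equation}\label{Eq:Xiz}
|\Xi^z|\le C\min\{\delta^2/d_+,\ |\delta|^{3/2}\rho^{-1/2}\},
\end{equation}
and $\Xi^z=0$ if $d\le0\le\delta$. This settles the part of $\Omega$ where $\tau\ge\tau''$.

Let $\rho_0=1/\tau_0$. For $\ell\in(0,1]$, inequality \eqref{Eq:D0} gives
\[
\int_{\rho_0}^\infty|\delta_\rho|\,d\rho\le C\big(\sqrt{\ell N}+N/\ell\big),
\]
where we use the quadratic term on $[\rho_0,\rho_0+\ell]$ and the linear ones elsewhere. Taking $\ell=N^{1/3}$ we find $|\delta|\le CN^{2/3}$ for $\rho\ge\rho_0$. In $\{\tau_0<\tau<\tau''\}$ we have $\cD\ge\delta_\rho^2$, so $|\delta|\le CN^{2/3}+C\sqrt{dN}$ there. In both cases \eqref{Eq:Xiz} yields $|\Xi^z|\le CN$, which we use for $\rho\le2\rho_0$. For $\rho\ge2\rho_0$, the argument of \eqref{Eq:Ray} gives $\delta_-\le CN\rho^{-2}$, and so
\[
\int_{2\rho_0}^\infty|\Xi^z|\rho^2d\rho\le CN^{3/2}\int_{2\rho_0}^\infty\rho^{-3/2}d\rho\le CN .
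\]
This proves \eqref{Eq:Top}.

\underline{Step 4:} \emph{Conclusion.} The right-hand side of \eqref{Eq:Box} is also at most $CLN(L)$. Letting first $P\to\infty$ and then $L\to\infty$, we obtain $E_1=E_2=E_3=0$ almost everywhere. From $E_3=0$ it follows that $v\ge u_0$.

The open set $\{0<v<\rho\}$ of the quadrant $\{\rho>0,\ z>0\}$ is not empty. Since $E_2=0$, on each of its components we have $\sqrt{\rho(\rho-v)}=d+t$ for some constant $t\le0$. By continuity, that component is the whole sector $\{0<d+t<\rho\}$. If $t<0$, then $\delta\ge c>0$ on the far part of a subsector, so $\int\delta^2/r^2=\infty$ there. This contradicts \eqref{Eq:Finite}.

Hence $\{0<v<\rho\}=\{\tau_0<\tau<\tau_1\}$, and $v=u_0$ in this sector. By connectedness, $v=0$ in $Z$. Finally, $E_1=0$ gives $|\nabla v|\le1$ in $\{v>\rho\}$. Integrating along horizontal rays from $\{\tau=\tau_0\}$, we get $v\le\rho$, and thus $v=u_0$, in $\{\tau<\tau_0\}$.
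\end{proof}

\section{Minimality of the cone}\label{Sec:Min}

\begin{proof}[Proof of Theorem~\ref{Th:Min}]
Let $n=4$. We show that $u_\eps$ is a global minimizer for all small $\eps>0$. If not, by homogeneity there is a sequence $\eps\to0$ for which $u_\eps$ does not minimize $J$ in $B_1$.

\underline{Step 1:} \emph{Choice of a competitor and of a scale.} Let $v$ be any competitor. For $\omega\in\mathbb S^2$ consider the functions $v(\rho\omega,\pm|z|)$. Almost all of them are competitors, and since $F_\eps$ is increasing, the average of their energies is at most $J[v]$. Therefore there is a minimizer $v_\eps\ge0$ in $B_1$, with the boundary data of $u_\eps$, which is axially symmetric and even in $z$. We extend it by $u_\eps$ outside $B_1$. It is continuous, and $J[v_\eps]<J[u_\eps]$.

By Proposition~\ref{Prop:Small} with $L=0$, the inequality $|v_\eps-u_\eps|\le\delta_0r$ fails somewhere. Rescaling at the largest radius where equality is attained, we may assume that $v_\eps$ is a minimizer in a ball of radius larger than $1$ and that
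\begin{equation}\label{Eq:Normal}
|v_\eps-u_\eps|\le\delta_0r\ \text{ for }r\ge1,\qquad\max_{\partial B_1}|v_\eps-u_\eps|=\delta_0 .
\end{equation}

\underline{Step 2:} \emph{Uniform bounds.} Let $e$, $\cD$, and $\cN$ refer to the pair $v_\eps$, $u_\eps$. For $L\ge1$ and $P\ge P_L$ we have $e=\cD\ge0$ in $\{|z|<L,\ \rho>P\}$. Since $\int e<0$, Proposition~\ref{Prop:Small} gives
\begin{equation}\label{Eq:Uniform}
\int_{K_{L,P}}e+\int_{\{|z|<L,\ \rho>P\}}\cD+c\int_{\{|z|>L\}}\cN\le C\int_{\{|z|=L,\ \tau>\tau'\}}\frac{\delta^2}r .
\end{equation}
Moreover,
\begin{equation}\label{Eq:BoxForm}
\int_{K_{L,P}}e=\int_{K_{L,P}}\big(\cL(v_\eps)-\cL(u_\eps)\big)-\int_{\partial K_{L,P}}\delta\,\sigma\cdot\mathbf n,
\end{equation}
where $\mathbf n$ is the outer normal. For $L=1$ and $P=P_1$, \eqref{Eq:Normal} shows that \eqref{Eq:BoxForm} is bounded below, and that the right-hand side of \eqref{Eq:Uniform} is bounded above, independently of $\eps$. Hence the integrals in \eqref{Eq:Finite} are uniformly bounded.

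\underline{Step 3:} \emph{The limit.} By truncation, $v_\eps\le\max_{\partial B_1}v_\eps\le C$ in $B_1$. Since $F_\eps\to F_0$ uniformly, the estimates recalled in Section~\ref{Sec:Prelim} are uniform in $\eps$. Along a subsequence, $v_\eps\to v$ locally uniformly and weakly in $H^1_{\rm loc}$.

The integrands converge uniformly and are convex in the gradient, and the fields $\sigma$ converge uniformly. By lower semicontinuity, $v$ satisfies \eqref{Eq:Finite}. Passing to the limit in \eqref{Eq:Uniform} with the help of \eqref{Eq:BoxForm}, we see that it also satisfies \eqref{Eq:Box}. Proposition~\ref{Prop:Rigid} now gives $v=u_0$. But \eqref{Eq:Normal} implies $\max_{\partial B_1}|v-u_0|=\delta_0$, a contradiction.
\end{proof}

\appendix
\section{The lower leaves}

Let $a=\sin\alpha$. For $t\ge0$ and $z\ge0$ we set
\[
\varsigma=\sqrt{a^2z^2+t},\qquad y=\varsigma-\rho\cos\alpha,\qquad
D_t=y+\frac{a^2t}{\varsigma^2}\Big(\frac9{20}\,y-\frac{y^2}{6\varsigma}\Big),
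\]
in the region where $y\ge0$. Note that $D_0=d$, and that $D_t$ is even in $z$ for $t>0$.

\begin{lemma}\label{Lem:Leaves}
If $\alpha$ is small enough, the following hold for $t>0$.
\begin{enumerate}
\item[(a)] $\partial_tD_t>0$. For each $x$ with $\rho>0$, the number $D_t(x)$ takes every value larger than $d_+(x)$ exactly once, and $t$ depends smoothly on $x$ and on that value.
\item[(b)] $|\nabla D_t|^2+D_t\Delta_2D_t<1$.
\item[(c)] $|e_\rho-\nabla D_t|^2>2+2\cos\alpha$ on $\{D_t=\rho\}$.
\item[(d)] $|\nabla D_t|\le C$ and $|\partial_zD_t-a|\le C(D_t-d)/\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta=t/\varsigma^2$ and $\xi=y/\varsigma$, which both lie in $[0,1]$. The constants in the $O(\cdot)$ terms below are absolute. We have $y\le D_t\le(1+a^2)y$ and $2\varsigma\,\partial_tD_t=1+O(a^2)$, which gives (a).

Next, $\varsigma_z^2=a^2(1-\theta)$ and $\varsigma_{zz}=a^2\theta/\varsigma$. Differentiating,
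\begin{align*}
\partial_\rho D_t&=-\cos\alpha\Big(1+a^2\theta\Big(\frac9{20}-\frac\xi3\Big)\Big),&
\partial_\rho^2D_t&=-\frac{a^2\theta\cos^2\alpha}{3\varsigma},\\
\partial_zD_t&=a\sqrt{1-\theta}+O(a^3\theta),&
\partial_z^2D_t&=\frac{a^2\theta+O(a^4\theta)}\varsigma .
\end{align*}
Therefore
\[
|\nabla D_t|^2=1-a^2\theta\Big(\frac1{10}+\frac{2\xi}3\Big)+O(a^4\theta),\qquad
D_t\Delta_2D_t=\frac{2\xi}3\,a^2\theta+O(a^4\theta).
\]
The sum is $1-a^2\theta/10+O(a^4\theta)$, which proves (b).

On $\{D_t=\rho\}$ we have $\xi=1/2+O(a^2)$, and so
\[
|e_\rho-\nabla D_t|^2=1-2\partial_\rho D_t+|\nabla D_t|^2=2+2\cos\alpha+\frac2{15}\,a^2\theta+O(a^4\theta).
\]
This proves (c). Finally, $|\partial_zD_t-a|\le C\theta$, while $D_t-d\ge\varsigma-az\ge\theta\varsigma/2\ge\theta\rho\cos\alpha/2$. This gives (d).
\end{proof}

\end{document}
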